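\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\title[Fourier Transforms and Springer Representations]{Fourier Transforms of Nilpotent Orbits and Springer Representations over Local Fields}
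\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the Fourier transform of a nilpotent orbit, for any reductive group over a local field of characteristic zero, by the polynomials in its Springer representation. For split $p$-adic groups with $p$ large, we prove positivity and a matching lower bound on the split Cartan subalgebra. As a consequence, we sharpen Harish-Chandra's estimate for an irreducible character according to its wave front set, and we find the exact integrability exponent of every character for several families of groups.
\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be $\mathbb{R}$ or a finite extension of $\mathbb{Q}_p$, and let $G=\mathbf{G}(F)$ be a connected reductive group with Lie algebra $\fg$. Complex groups are regarded as real groups. Harish-Chandra proved that the character of an irreducible, admissible representation $\pi$ satisfies
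$$|\Theta_\pi(\exp X)|\leq C|\varpi(X)|^{-1}$$
near zero, where $\varpi$ is the product of the positive roots. This estimate does not distinguish the trivial representation from a generic one. Near the identity, $\Theta_\pi$ is governed by the Fourier transforms $\widehat{\cO}$ of the nilpotent orbits in its wave front set $\WF(\pi)$. A better estimate therefore requires knowing how large these functions are.

For $\GL(n,F)$ they were computed by Howe \cite{Ho} when $F$ is $p$-adic and by Harris \cite{Ha} when $F=\mathbb{R}$. On the diagonal matrices, both formulas read
\begin{equation}\label{GLn}
\widehat{\cO}(X)=c\sum_M \frac{|\varpi_M(X)|}{|\varpi(X)|},\qquad c>0,
\end{equation}
where $M$ runs over the Levi subgroups that contain the diagonal torus and lie in the conjugacy class attached to $\cO$. The polynomials $\varpi_M$ span the Springer representation of $\cO$. For real groups in general, $\varpi\widehat{\cO}$ is given on each chamber by a polynomial in the Springer representation \cite{HK}, \cite{R}. This statement comes from differential equations and has no literal meaning over a $p$-adic field. We show that, as a statement about size, it holds over every $F$.

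Boldface letters denote orbits and varieties over $\overline{F}$, and $d(\cO)$ denotes half the dimension of an orbit. The Springer representation $\sigma(\bO)$ of a nilpotent orbit $\bO$ is a space of polynomials in the roots, with rational coefficients and of degree $\deg\varpi-d(\bO)$. Choose a basis $\{P_i\}$, and for $X\in\fg$ regular semisimple put
$$\Xi_{\bO}(X)=\max_{i,\ w\in W}\frac{|P_i(wX)|}{|\varpi(X)|}.$$
Here $W$ is the absolute Weyl group, and the normalized absolute value of $F$ is extended to $\overline{F}$. Thus $\Xi_{\bO}=1$ for the zero orbit and $\Xi_{\bO}=|\varpi|^{-1}$ for the regular orbit. If $\mathcal{W}$ is a union of nilpotent orbits, then $\Xi_{\mathcal{W}}$ is the maximum of the $\Xi_{\bO}$ over the maximal orbits in the Zariski closure of $\mathcal{W}$.

\begin{theorem}\label{upper}
Let $G$ and $F$ be arbitrary.\\
(i) If $\cO\subset\bO(F)$ is a nilpotent $G$-orbit, then $|\widehat{\cO}(X)|\leq C\,\Xi_{\bO}(X)$ for all regular semisimple $X\in\fg$.\\
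(ii) If $\pi$ is irreducible, then $|\Theta_\pi(\exp X)|\leq C\,\Xi_{\WF(\pi)}(X)$ for all regular semisimple $X$ near zero.
\end{theorem}

The next theorem shows that $\Xi_{\bO}$ is the correct majorant. Up to bounded factors, it extends \eqref{GLn} to every orbit of a split group, including those that are not induced. We write $\asymp$ when the ratio of two functions lies between positive constants.

\begin{theorem}\label{lower}
Suppose that $F$ is $p$-adic, $G$ is split, and $p$ is large in terms of the root datum. Let $\fa'$ be the regular set of a split Cartan subalgebra.\\
(i) Every $\widehat{\cO}$ is strictly positive on $\fa'$, and for every $\bO$,
$$\sum_{\cO\subset\bO(F)}\widehat{\cO}\asymp\Xi_{\bO}\quad\text{on }\fa'.$$
(ii) If $\pi$ is irreducible, then there are constants $c_{\cO}>0$, indexed by the maximal orbits in $\WF(\pi)$, such that
$$\Theta_\pi(\exp X)=(1+o(1))\sum c_{\cO}\widehat{\cO}(X)\quad\text{as }X\rightarrow0\text{ in }\fa'.$$
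In particular, $\Theta_\pi\circ\exp$ has no zeros on $\fa'$ near the origin.
\end{theorem}

We apply these results to a problem of Glazer, Gordon, and Hendel \cite{GGH}. Let $\kappa(\pi)$ be the supremum of the $\kappa$ for which $|\Theta_\pi|^\kappa$ is integrable near the identity. They deduced from Harish-Chandra's estimate that $\kappa(\pi)\geq1+2/h$, where $h$ is the largest Coxeter number of a simple factor. They also studied Richardson orbits and computed $\kappa(\pi)$ for $p$-adic $\GL(n)$.

For a Levi subgroup $\mathbf{L}$ over $\overline{F}$, let $b(\mathbf{L})$ be the dimension of a Borel subgroup of its derived group. For a closed union $\bW$ of nilpotent orbits, put
\begin{equation}\label{kappa}
\kappa(\bW)=\min_{\mathbf{L}}\ \frac{2\,b(\mathbf{L})}{\dim(\bW\cap\operatorname{Lie}\mathbf{L})}.
\end{equation}
Fractions with denominator zero count as $\infty$. If $G$ is split and $\mathcal{W}\subset\fg$, define $\kappa_F(\mathcal{W})$ in the same way, using the sets $\mathcal{W}\cap\fl$ for split Levi subalgebras $\fl\subset\fg$.

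\begin{theorem}\label{exponent}
Let $\bW$ be the Zariski closure of $\WF(\pi)$.\\
(i) For all $G$ and $F$, we have $\kappa(\pi)\geq\kappa(\bW)$.\\
(ii) Equality holds if $G$ is a complex group or $G=\GL(n,F)$.\\
(iii) Under the hypotheses of Theorem \ref{lower}, $\kappa(\bW)\leq\kappa(\pi)\leq\kappa_F(\WF(\pi))$. The two bounds coincide for every $\pi$ if $G$ is $\Sp(2n,F)$ or $G_2(F)$.
\end{theorem}

For example, the character of a minimal representation of $E_8$ is in $L^\kappa$ near the identity for all $\kappa<2$, whereas Harish-Chandra's estimate gives $\kappa<16/15$. We do not determine $\kappa(\pi)$ exactly for all groups.

Section two contains a fact about Springer representations. In section three we combine it with Harish-Chandra descent to prove Theorem \ref{upper}. Sections four and five prove Theorem \ref{lower}; the point there is that descent at a split element preserves a suitable notion of positivity. Section six treats integrability. Induction by descent and homogeneity goes back to Harish-Chandra; see \cite{T} for a recent use.

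\section{The Ideal Generated by a Springer Representation}

In this section, we work over $\overline{F}\cong\mathbb{C}$ and use Borel-Moore homology with rational coefficients. Fix a Borel subgroup $B=HN$, and let $S=\mathbb{Q}[\fh]$. A closed, irreducible, $H$-stable subvariety $V\subset\fn$ has a class $[V]\in H^H_*(\fn)=S$. Degenerating $V$ to a union of coordinate subspaces \cite[Chapter 8]{MS} gives
\begin{equation}\label{multideg}
[V]=\sum_{J\subset\Delta^+}m_J\prod_{\alpha\in\Delta^+\setminus J}\alpha,\qquad m_J\in\mathbb{Z},
\end{equation}
where $m_J=0$ unless the root coordinates indexed by $J$ are algebraically independent on $V$. Let $\cB$ be the flag variety, let $\mu:T^*\cB\rightarrow\mathcal{N}$ be the Springer resolution, and put $\cB_e=\mu^{-1}(e)$. The following facts are found in \cite{BM}, \cite{J}, \cite{Ht}, and \cite{CG}.

\begin{theorem}[Springer, Borho-MacPherson, Joseph, Hotta]\label{springer}
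Every irreducible component $V$ of $\overline{\bO\cap\fn}$ has dimension $d(\bO)$ and is the closure of $B\cdot(\fn\cap w\fn)$ for some $w\in W$. The classes $[V]$ span the $W$-stable space $\sigma(\bO)$. For $e\in\bO$, their degree is $k=\dim\cB_e$, and the natural map $\sigma(\bO)\rightarrow H^{2k}(\cB_e)$ is injective.
\end{theorem}

The next proposition is close to Kato's theorem that the homology of a Springer fiber is generated by its top degree \cite{K}. We include a direct proof.

\begin{proposition}\label{ideal}
If $V\subset\overline{\bO}\cap\fn$ is closed, irreducible, and $H$-stable, then $[V]$ lies in the ideal $I=S\cdot\sigma(\bO)$.
\end{proposition}

\begin{proof}
For a locally closed, invariant set $Y\subset\mathcal{N}$, put
$$M(Y)=H^G_*(\mu^{-1}Y)\cong H^H_*(Y\cap\fn),\qquad A(Y)=H^G_*(\mu^{-1}Y\times_Y\mu^{-1}Y).$$
For $c\in A(Y)$ and $P\in S=H^*_G(\cB)$, define $c*P=p_{1*}(p_2^*P\cap c)\in M(Y)$. This operation commutes with closed inclusions and with restriction to open subsets of $Y$. We have $M(\mathcal{N})=S$, on which $A(\mathcal{N})\cong S\rtimes W$ acts in the usual way \cite{L}. Hence $A(\mathcal{N})*I\subset I$. Springer fibers have no odd homology \cite{DLP}, so neither does any $A(Y)$. In particular, restriction from $A(Y)$ to an open subset is surjective.

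We show by induction on the number of orbits that $M(Y)$ maps into $I$ for every closed $Y\subset\overline{\bO}$. Let $\bO'=G\cdot e'$ be open in $Y$, and let $Z$ be the stabilizer of $e'$. Up to shifts, $M(\bO')=H^Z_*(\cB_{e'})$ and $A(\bO')=H^Z_*(\cB_{e'}\times\cB_{e'})$.

By Theorem \ref{springer}, there are a component $D$ of $\cB_e$ and a polynomial $P\in\sigma(\bO)$ with $\int_DP=1$. Choose a curve $g_t$ in $G$ with $g_te\rightarrow e'$. The limit of the cycles $g_tD$ lies in $\cB_{e'}$ and is homologous to $D$ in $\cB$. By odd vanishing, its class lifts to $H^{Z^0}_{2k}(\cB_{e'})$. Averaging over $Z/Z^0$, we obtain $\beta\in H^Z_{2k}(\cB_{e'})$ with $\int_\beta P=1$ in $H^0_Z(\mathrm{pt})=\mathbb{Q}$.

Now let $a\in M(Y)$, and extend $a|_{\bO'}\boxtimes\beta$ to a class $c\in A(Y)$. Then $a-c*P$ vanishes over $\bO'$, so it comes from $M(Y\setminus\bO')$ and maps into $I$ by induction. Since $c*P$ also maps into $I$, so does $a$.
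\end{proof}

We write $\Xi^L$ for the majorants formed with respect to a Levi subgroup $L\supset H$. They are invariant under translation by the center of $\fl$.

\begin{corollary}\label{mono}
If $\bO_L\subset\overline{\bO}\cap\fl$ is an $L$-orbit, then $\Xi^L_{\bO_L}\leq C\,\Xi_{\bO}$ on bounded subsets of $\fh(\overline{F})$. The case $L=G$ is allowed.
\end{corollary}

Indeed, let $V$ be a component of $\overline{\bO_L\cap\fn}$, and let $[V]_L$ be its class in $\fn\cap\fl$. Its class in $\fn$ is $[V]_L\varpi/\varpi_L$. By the proposition, $[V]_L/\varpi_L=\sum Q_iP_i/\varpi$ with $Q_i\in S$, and the $Q_i$ are bounded on bounded sets.

\section{Harish-Chandra Descent and the Upper Bound}

In this section, we prove Theorem \ref{upper}. Fix a nondegenerate invariant form on $\fg$ and a nontrivial character $\psi$ of $F$, and write $\widehat{\nu}(X)=\int\psi\langle X,\xi\rangle\,d\nu(\xi)$. An orbit $\cO$ also stands for its symplectic measure, so that
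\begin{equation}\label{scale}
\widehat{\cO}(tX)=|t|^{-d(\cO)}\,\widehat{t\cO}(X),\qquad t\in F^\times,
\end{equation}
and $t\cO=\cO$ if $t$ is a square.

A \emph{nilpotent distribution} is an invariant, tempered distribution supported on the nilpotent cone. If $F$ is $p$-adic, it is a linear combination of orbits. We say that $\nu$ has \emph{degree} $a$ if $\widehat{\nu}(tX)=|t|^{-a}\widehat{\nu}(X)$ for all nonzero squares $t$.

Call an invariant, locally integrable function $T$ defined near $0\in\fg$ \emph{admissible} in the following cases. If $F$ is $p$-adic, it agrees near zero with the Fourier transform of a nilpotent distribution. If $F=\mathbb{R}$, it is killed by an ideal of finite codimension in the invariant differential operators with constant coefficients. Let $\WF(T)$ be the fiber at zero of its wave front set, with $0$ included. In the $p$-adic case we use Heifetz's definition \cite{He}, with scaling by squares. By definition, $\WF(\pi)=\WF(\Theta_\pi\circ\exp)$.

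\begin{theorem}[Harish-Chandra]\label{HC}
(i) The function $|\varpi|^{-1}$ is locally integrable on $\fg$. Admissible functions are continuous on the regular set. If $F=\mathbb{R}$ and $T$ is admissible, then $\varpi T$ extends analytically to a neighborhood of zero from each chamber of each Cartan subalgebra.\\
(ii) Let $\nu$ be a nilpotent distribution, and let $s\in\fg$ and $g\in G$ be semisimple. Up to smooth, nonvanishing factors, the functions $\widehat{\nu}(s+Y)$ and $\Theta_\pi(g\exp Y)$ are admissible on the centralizers of $s$ and $g$ in $\fg$.
\end{theorem}

See \cite{V} for $F=\mathbb{R}$, and \cite{HC} and \cite[Section 4.1]{BP} for $p$-adic $F$. The next lemma is essentially contained in \cite{BV}, but we need it in a pointwise form.

\begin{lemma}[Barbasch-Vogan]\label{expand}
(i) An admissible $T$ has an asymptotic expansion $\sum_{j\geq0}\widehat{\nu_j}$ at zero, where the $\nu_j$ are nilpotent distributions of strictly decreasing degrees supported in $\WF(T)$. For each $k$ there is an $m$ such that, on the regular set near zero,
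$$\Big|T-\sum_{j<k}\widehat{\nu_j}\Big|\leq C\sum_{j=k}^m|\widehat{\nu_j}|.$$
(ii) If $\nu$ has degree $a$ and $\cO$ is a maximal orbit in $\supp\nu$, then $a\leq d(\cO)$.
\end{lemma}

\begin{proof}
If $F$ is $p$-adic, write $T=\widehat{\nu}$ and group the orbits by dimension. Only the support condition needs an argument. If $e\neq0$ lies in a maximal orbit of $\supp\nu$ and $\Lambda$ is a lattice, then $te+\Lambda$ meets no other orbit of the support for large squares $t$. Hence $\nu(te+\Lambda)\neq0$, and $e\in\WF(T)$.

Let $F=\mathbb{R}$. The Taylor series of $\varpi T$ on the chambers define homogeneous, invariant functions $T_j$, with remainders $O(\|X\|^n|\varpi(X)|^{-1})$ for arbitrarily large $n$. Since $|\varpi|^{-1}$ is locally integrable and homogeneous, it is tempered. Thus $T_j=\widehat{\nu_j}$ for a tempered $\nu_j$ of some degree $a_j$, and
$$\int(\chi T)(tX)f(X)\,dX\sim\sum_jt^{-a_j}\nu_j(\widehat{f}),\qquad t\rightarrow0^+,$$
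for every Schwartz function $f$ and every cutoff $\chi$ equal to one near zero. Suppose that $\widehat{f}$ has compact support disjoint from $\WF(T)$ and that $\chi$ has small support. Then the left side is $O(t^n)$ for all $n$. Hence $\supp\nu_j\subset\WF(T)$, and this set is nilpotent because of the differential equations. By Krull's theorem, a convergent power series lies in the ideal generated by finitely many of its homogeneous terms. This gives the inequality.

For (ii), restrict $\nu$ to a Slodowy slice at $e\in\cO$. Near $e$, the restriction is a nonzero combination of derivatives of $\delta_e$, homogeneous for the contracting action on the slice. The measure $\delta_e$ corresponds to $a=d(\cO)$, and each derivative lowers $a$.
\end{proof}

\begin{lemma}\label{wf}
Let $s$ be semisimple with centralizer $\fl$, and put $T(Y)=\widehat{\nu}(s+Y)$ for $Y\in\fl$. Then $\WF(T)\subset\supp\nu\cap\fl$.
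\end{lemma}

\begin{proof}
Since $\supp\nu$ is a closed cone, it contains every fiber of the wave front set of $\widehat{\nu}$. The map $(U,Y)\mapsto e^{\ad U}(s+Y)$ gives coordinates $\fl^\perp\times\fl$ near $s$, in which $\widehat{\nu}$ becomes $1\otimes T$. Its differential at the origin preserves $\fl^\perp$ and is the identity on $\fl$. The lemma follows from the invariance of wave front sets under analytic changes of coordinates, which is proved in \cite{He} for $p$-adic $F$.
\end{proof}

\begin{proposition}\label{bound}
If $T$ is admissible, then $|T|\leq C\,\Xi_{\WF(T)}$ on the regular set near zero.
\end{proposition}

\begin{proof}
We argue by induction on the semisimple rank. There are finitely many classes of Cartan subalgebras, so we may work near zero in one of them, $\ft$. By Lemma \ref{expand} and Corollary \ref{mono}, it suffices to show $|\widehat{\nu}|\leq C\,\Xi_{\mathcal{W}}$ when $\nu$ has degree $a$ and support $\mathcal{W}$. The function $\widehat{\nu}$ is polynomial along the center of $\fg$ (constant if $F$ is $p$-adic), with coefficients of the same type on $[\fg,\fg]$. So we may assume that $\fg$ is semisimple and nonzero.

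Let $0\neq s\in\ft$, and let $\fl$ be its centralizer. By Theorem \ref{HC}, Lemma \ref{wf}, the inductive hypothesis, and Corollary \ref{mono},
$$|\widehat{\nu}(s+Y)|\leq C\,\Xi^L_{\mathcal{W}\cap\fl}(Y)=C\,\Xi^L_{\mathcal{W}\cap\fl}(s+Y)\leq C'\,\Xi_{\mathcal{W}}(s+Y)$$
for small $Y\in\ft$. The estimate therefore holds on any compact annulus in $\ft\setminus\{0\}$. By Lemma \ref{expand}(ii), $|t|^{-a}\Xi_{\mathcal{W}}(X)\leq\Xi_{\mathcal{W}}(tX)$ for $|t|\leq1$. Scaling the annulus by small squares completes the proof.
\end{proof}

Part (ii) of Theorem \ref{upper} is a special case. Part (i) follows because both sides have the same homogeneity.

\section{Applications of Two Theorems of DeBacker}

In this section, $F$ is $p$-adic and $G$ is split, with split Cartan subalgebra $\fa$. Let $\fo$ be the ring of integers, $\fp=\tau\fo$ its maximal ideal, and $q=|\tau|^{-1}$. We take $p$ large in terms of the root datum. In particular, the hypotheses of \cite{D1} and \cite{D2} hold for all Levi subgroups of $G$.

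For $x$ in the extended building, let $\fg_{x,r}$ and $G_{x,r}$ be the Moy-Prasad filtrations. Choose the invariant form to be perfect on a Chevalley lattice, and choose $\psi$ trivial on $\fp$ but not on $\fo$. Then $\fg_{x,r}$ and $\fg_{x,(-r)+}$ are dual lattices. A \emph{coset of depth} $r$ is a set $E+\fg_{x,r+}$ with $E\in\fg_{x,r}$. Up to conjugacy, there are finitely many of each depth.

We recall three facts from \cite{AD}. The set $\fg_r=\bigcup_x\fg_{x,r}$ is open and closed. A coset $E+\fg_{x,r+}$ of depth $r$ contains a nilpotent element if and only if $E\in\fg_{r+}$. Finally, $\fg_{r+}\cap\fl=\fl_{r+}$ for a Levi subalgebra $\fl$.

\begin{theorem}[DeBacker \cite{D1}]\label{param}
A coset of depth $r$ that contains a nilpotent element has the form $e+\fg_{x,r+}$, where $(e,h,f)$ is a possibly zero $\mathfrak{sl}_2$-triple adapted to $(x,r)$. This means that $e\in\fg_{x,r}$, $h\in\fg_{x,0}$, and $f\in\fg_{x,-r}$. For any such triple:\\
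(i) its cocharacter $\lambda$ lies in a split torus whose apartment contains $x$;\\
(ii) every nilpotent orbit that meets the coset has $e$ in its closure;\\
(iii) the intersection of $G\cdot e$ with the coset is $G_{x,0+}\cdot e$.
\end{theorem}

\begin{theorem}[DeBacker \cite{D2}]\label{homog}
Let $D$ be an invariant distribution, and let $r\in\mathbb{R}$. Suppose that $D(E+\fg_{x,r+})=0$ whenever $r'\leq r$, $E\in\fg_{x,r'}$, and $E+\fg_{x,r'+}$ contains no nilpotent element. Then $\widehat{D}$ agrees on $\fg_{-r}$ with the Fourier transform of a nilpotent distribution.
\end{theorem}

Call a nilpotent distribution \emph{$r$-positive} if it is nonnegative on every coset of depth $r$. The proof of the next lemma moves a lattice along $\lambda$, as in \cite{MW} and \cite{D2}, and keeps track of signs.

\begin{lemma}\label{prop}
If $\nu$ is $r_0$-positive, then it is $r$-positive for all $r\leq r_0$.
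\end{lemma}

\begin{proof}
We need only consider cosets $e+\fg_{x,r+}$ as in Theorem \ref{param}. We use descending induction on $\dim G\cdot e$, for all $r\leq r_0$ at once. Put $x_t=x+\frac{t-r}{2}\lambda$, so that the triple is adapted to $(x_t,t)$. Set
$$\Lambda_t=\fg_{x_t,t+},\qquad\phi(t)=\nu(e+\Lambda_t).$$
The lattice $\Lambda_t$ is locally constant off a discrete set of $t$. Indicating $\lambda$-weights in parentheses, we have for small $\epsilon>0$
$$\Lambda_{t+\epsilon}=\Lambda_t+\fg_{x_t,t}(>2),\qquad\Lambda_{t-\epsilon}=\Lambda_t+\fg_{x_t,t}(<2).$$

For $j\geq1$, the operator $\ad e\,\ad f$ preserves $\fg_{x_t,t}(j+2)$, and its eigenvalues there are positive integers prime to $p$. Hence $\ad e$ maps $\fg_{x_t,0}(j)$ onto $\fg_{x_t,t}(j+2)$. Treating one weight at a time, we see that $\exp\fg_{x_t,0}(>0)$ is transitive on $e+\fg_{x_t,t}(>2)$. So all the $\Lambda_t$-cosets in $e+\Lambda_{t+\epsilon}$ are conjugate, and $\phi(t)$ is a positive multiple of $\phi(t+\epsilon)$.

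Next, let $t\leq r_0$, and consider a $\Lambda_t$-coset in $e+\Lambda_{t-\epsilon}$. It has depth $t$. If it meets $G\cdot e$, then by Theorem \ref{param}(iii) it is conjugate to $e+\Lambda_t$ under $G_{x_{t-\epsilon},0+}\subset G_{x_t,0}$. Otherwise, by Theorem \ref{param}(ii), it meets only nilpotent orbits of larger dimension, and $\nu$ is nonnegative on it by induction. Thus $\phi(t)\geq0$ implies $\phi(t-\epsilon)\geq0$.

Starting from $\phi(r_0)\geq0$, we reach $\phi(r)\geq0$ in finitely many steps.
\end{proof}

Let $\fl\supset\fa$ be a Levi subalgebra. Call $s\in\fa(\fo)$ \emph{good for} $L$ if it is central in $\fl$ and $|\alpha(s)|=1$ for every root $\alpha$ outside $L$. Put $\delta=1/(4\dim\fg)$, and fix $0<\rho<\delta/\dim\fg$. We use the same $\delta$ and $\rho$ for all Levi subgroups of $G$.

\begin{proposition}\label{descent}
Let $\nu$ be a nilpotent distribution on $\fg$, and let $s$ be good for $L$. There is a nilpotent distribution $\nu_s$ on $\fl$ such that $\widehat{\nu}(s+Y)=\widehat{\nu_s}(Y)$ on $\fl_\rho$. Every point of the building of $L$ has a translate $x$ along the center of $L$, independent of $\nu$ and $s$, such that
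\begin{equation}\label{mass}
\nu_s(E+\fl_{x,(-\rho)+})=\nu(E+\fg_{x,(-\rho)+})\qquad\text{for all }E\in\fl_{x,-\rho}.
\end{equation}
\end{proposition}

The first assertion is a Lie algebra version of a theorem of Adler and Korman \cite{AK}. Central translation does not change the filtration of $\fl$, so \eqref{mass} covers every coset of depth $-\rho$ in $\fl$.

\begin{proof}
Let $x$ lie in the building of $L$, and let $u>0$, $s'\in s+\fl_{x,0+}$, and $E\in\fl_{x,-u}$. We claim that
\begin{equation}\label{average}
\frac{1}{\operatorname{vol}\fl_{x,u}}\int_{\fl_{x,u}}\widehat{\nu}(s'+Y)\,\overline{\psi}\langle E,Y\rangle\,dY=\int_{E+\fg_{x,(-u)+}}\psi\langle s',\xi\rangle\,d\nu(\xi).
\end{equation}
The right side is the average of $\widehat{\nu}(s'+Z)\overline{\psi}\langle E,Z\rangle$ over $Z\in\fg_{x,u}$. Decompose elements of $\fg_{x,u}$ as $U_-+Y+U_+$, with $Y\in\fl$ and $U_\pm$ in opposite nilradicals, and put
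$$\Phi(U_-+Y+U_+)=e^{\ad U_+}e^{\ad U_-}(s'+Y)-s'.$$
This map is the sum of $Y+[U_++U_-,s]$ and a remainder that carries congruences modulo $\fg_{x,v}$ to congruences modulo $\fg_{x,v+}$. Since $s$ is good, the first summand is bijective on each $\fg_{x,v}/\fg_{x,v+}$. Hence $\Phi$ is a measure-preserving bijection of $\fg_{x,u}$. Moreover, $\langle E,\Phi-Y\rangle\in\fp$. Substituting $Z=\Phi$ and using invariance proves \eqref{average}.

Define $D$ on $\fl$ by letting $\widehat{D}(Y)$ equal $\widehat{\nu}(s+Y)$ on $\fl_\rho$ and zero elsewhere. Suppose that $u\geq\rho$ and that $E+\fl_{x,(-u)+}$ contains no nilpotent element. By the facts from \cite{AD}, neither does $E+\fg_{x,(-u)+}$, so \eqref{average} vanishes for all $s'$. Cutting $\fl_{x,\rho}$ into cosets of $\fl_{x,u}$, we get $D(E+\fl_{x,(-\rho)+})=0$. Theorem \ref{homog} now provides $\nu_s$.

To prove \eqref{mass}, we may assume that $x$ lies in the apartment of $\fa$. Let $\beta$ be a central cocharacter of $L$ that is nontrivial on every root outside $L$. For each such root, the set of $t\in[0,1]$ for which its value at $x+t\beta$ is within $\delta$ of an integer has measure $2\delta$. So we can translate $x$ to avoid all these sets. Then every $\xi\in\fg_{x,-\rho}$ is a sum $\xi_L+\xi'$ with $\xi_L\in\fl_{x,-\rho}$ and $\xi'\in\fl^\perp\cap\fg_{x,\delta}$.

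Suppose that $\xi$ is nilpotent, and put $n=\dim\fg$. Every nonzero term in the expansion of $(\ad\xi-\ad\xi')^n$ contains $\xi'$, so $(\ad\xi_L)^n$ raises the filtration by at least $\delta-(n-1)\rho>0$. Thus all eigenvalues of $\ad\xi_L$ on $\fg$ have absolute value less than one. Since $\xi_L\in[\fg,\fg]$ and $p$ is large, the semisimple part of $\xi_L$ is $\mathbf{L}(\overline{F})$-conjugate to an element of $\fa(\overline{F})$ whose coordinates have absolute value less than one. Therefore $\langle s,\xi\rangle=\langle s,\xi_L\rangle\in\fp$.

We have shown that $\psi\langle s,\xi\rangle=1$ on $\supp\nu\cap\fg_{x,-\rho}$. So \eqref{average}, with $s'=s$ and $u=\rho$, reduces to \eqref{mass}.
\end{proof}

\section{Fourier Transforms on a Split Cartan Subalgebra}

In this section, we prove Theorem \ref{lower}, keeping the notation of section four. Since $p$ is large, the roots $\alpha$ with $|\alpha(X)|<1$ form a Levi subsystem for every $X\in\fa(\fo)$. Projecting to the center of the corresponding $\fl$, we can write $X=s+Y$ with $s$ good for $L$ and $Y\in\fa(\fp)$.

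\begin{lemma}\label{nonneg}
If $\nu$ is $(-\rho)$-positive, then $\widehat{\nu}(X)\geq0$ for all regular $X\in\fa(\fo)$.
\end{lemma}

\begin{proof}
For a torus, $\nu$ is a nonnegative multiple of $\delta_0$. In general, we may discard the central component of $X$ and write $X=\tau^m(s+Y)$ as above, with $m\geq0$ and $L\neq G$. The direct image $\nu'$ of $\nu$ under multiplication by $\tau^m$ is $(m-\rho)$-positive. By Lemma \ref{prop}, it is $(-\rho)$-positive, and by \eqref{mass} so is $\nu'_s$. Hence $\widehat{\nu}(X)=\widehat{\nu'_s}(Y)\geq0$ by induction on the semisimple rank.
\end{proof}

\begin{proposition}\label{dominate}
There is a constant $c>0$ such that
$$\widehat{\cO}(s+Y)\geq c\,\widehat{\cO_L}(Y)$$
whenever $s$ is good for $L$, $\cO_L\subset\overline{\cO}\cap\fl$ is an $L$-orbit, and $Y\in\fa(\fp)$ is regular in $\fl$.
\end{proposition}

\begin{proof}
Let $\nu=\cO$. If a coset $E+\fl_{x,(-\rho)+}$ of depth $-\rho$ meets $\cO_L$, then the open set $E+\fg_{x,(-\rho)+}$ meets $\cO$. By \eqref{mass}, $\nu_s$ is strictly positive on such a coset and nonnegative on all the others, with values independent of $s$. There are finitely many cosets up to conjugacy, so $\nu_s-c\,\cO_L$ is $(-\rho)$-positive for small $c$. Now apply Lemma \ref{nonneg} to $L$.
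\end{proof}

Taking $\cO_L=0$ and using \eqref{scale}, we see that $\widehat{\cO}>0$ on $\fa'$. Taking $L=G$ and $s=0$, we see that $\widehat{\cO'}/\widehat{\cO}$ is bounded on $\fa'\cap\fa(\fp)$ for $\cO'\subset\overline{\cO}$. If $\cO'\neq\cO$, this ratio tends to zero at the origin by homogeneity. The coefficients of the maximal orbits in the local character expansion are positive by \cite{MW}. This proves Theorem \ref{lower}(ii).

In view of Theorem \ref{upper}, it remains to prove the lower bound in part (i). By homogeneity, we may take $X\in\fa'\cap\fa(\fo)$. For $n\geq0$, let $L_n$ be the Levi subgroup whose roots satisfy $|\alpha(X)|\leq q^{-n}$. After conjugating $X$ by $W$, we may assume that all the $L_n$ are standard. Let $\operatorname{pr}_n:\fn\rightarrow\fn\cap\fl_n$ be the projection, and let $V$ be a component of $\overline{\bO\cap\fn}$. If $m_J\neq0$ in \eqref{multideg}, then $J$ contains at most $\dim\operatorname{pr}_nV$ roots of $L_n$. Hence
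\begin{equation}\label{tropical}
\frac{|[V](X)|}{|\varpi(X)|}\leq\max_{m_J\neq0}\ \prod_{\alpha\in J}|\alpha(X)|^{-1}\leq\prod_{n\geq1}q^{\dim\operatorname{pr}_nV}.
\end{equation}

By Theorem \ref{springer}, the $F$-points of $V$ are Zariski dense. Choose a generic one, $e$, and put $\cO_n=L_n\cdot\operatorname{pr}_ne$. Then $\cO_0\subset\bO(F)$. The dimension statement of Theorem \ref{springer}, applied to $L_n$, gives $d(\cO_n)\geq\dim\operatorname{pr}_nV$. Contracting by a central cocharacter of $L_{n+1}$ shows that $\cO_{n+1}\subset\overline{\cO_n}$.

We claim that any such chain of orbits, with $\cO_{n+1}=\cO_n$ when $L_{n+1}=L_n$, satisfies
\begin{equation}\label{chain}
\widehat{\cO_0}(X)\geq c'\prod_{n\geq1}q^{d(\cO_n)}
\end{equation}
with $c'>0$ depending only on $G$. This is trivial for a torus. Otherwise, discard the central component of $X$, and let $m$ be the largest index with $L_m=G$. By \eqref{scale} and Proposition \ref{dominate},
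$$\widehat{\cO_0}(X)=q^{md(\cO_0)}\,\widehat{\tau^m\cO_0}(\tau^{-m}X)\geq c\,q^{md(\cO_0)}\,\widehat{\tau^m\cO_{m+1}}(\tau^{-m}X).$$
The claim follows by induction, applied to $L_{m+1}$. The classes $[V]$ span the $W$-stable space $\sigma(\bO)$, so \eqref{tropical} and \eqref{chain} complete the proof of Theorem \ref{lower}.

For two families of groups, known formulas can replace section four. For a complex group, $\fa$ denotes any Cartan subalgebra.

\begin{proposition}\label{complex}
Let $G$ be a complex group, or $\GL(n,F)$ for any $F$. Then $|\Theta_\pi(\exp X)|\asymp\Xi_{\WF(\pi)}(X)$ for $X\in\fa'$ near zero.
\end{proposition}

In these cases, $\WF(\pi)$ is the closure of one orbit $\cO$, and the leading term of the character is a nonzero multiple of $\widehat{\cO}$ \cite{MW}, \cite{R}. We have $|\widehat{\cO}|\asymp\Xi_{\bO}$ on $\fa'$. For $\GL(n,F)$, this follows from \eqref{GLn}. For a complex group, it follows from Hotta and Kashiwara's theorem \cite{HK} that the numerator of $\widehat{\cO}$ is a nonzero multiple of $\sum|P_i|^2$, where the $P_i$ form an orthonormal basis of the holomorphic Springer representation. By Proposition \ref{bound} and homogeneity, each later term of the expansion is $o(\Xi_{\bO})$ at zero. Lemma \ref{expand}(i), with $k=1$, finishes the proof.

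\section{Integrability Exponents of Characters}

In this section, we prove Theorem \ref{exponent}. Part (i) is a case of the following statement.

\begin{proposition}\label{Lp}
Let $T$ be admissible with $\WF(T)\subset\bW$. If $0<\kappa<\kappa(\bW)$, then $|T|^\kappa$ is integrable near zero.
\end{proposition}

\begin{proof}
By a theorem of Harish-Chandra, $|\varpi|$ times the orbital integral of a test function is bounded. In view of the Weyl integration formula, it suffices to show that $|T|^\kappa|\varpi|$ is integrable near zero in each Cartan subalgebra $\ft$. We prove this by induction on the semisimple rank. As in Proposition \ref{bound}, we may assume that $\fg$ is semisimple and nonzero, and that $T=\widehat{\nu}$ with $\nu$ of degree $a\leq\frac12\dim\bW$.

A Levi subgroup of a Levi subgroup is again a Levi subgroup. So Lemma \ref{wf} and the inductive hypothesis give integrability near each $s\neq0$, and hence on a compact annulus. Scaling the annulus by a square $t$ multiplies the integral by $|t|^{b(\mathbf{G})-\kappa a}$, because $b(\mathbf{G})=\dim\ft+\deg\varpi$. The exponent is positive, so the resulting geometric series converges.
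\end{proof}

Now let $G$ be split or complex. For $X\in\fa'$, the orbital integral of $f$ is a constant multiple of $|\varpi(X)|^{-1}\int_K\int_{\fn}f(k\cdot(X+U))\,dU\,dk$, where $K$ is a good maximal compact subgroup. Thus, if $|T|^\kappa$ is integrable near $0\in\fg$, then $|T|^\kappa|\varpi|$ is integrable near $0\in\fa$.

Suppose that for arbitrarily small $s\in\fa$ with centralizer $\fl$, we have $|T(s+Y)|\geq c_s\,\Psi(Y)$ for small $Y\in\fa$, with $c_s>0$. Here $\Psi$ is to be positive almost everywhere, invariant under the center of $\fl$, and homogeneous of degree $-d<0$ under squares. The geometric series for $\fl$ then diverges unless $\kappa d<b(\mathbf{L})$.

For part (ii) of Theorem \ref{exponent}, Proposition \ref{complex} and Corollary \ref{mono} allow us to take $\Psi=\Xi^L_{\bO_L}$ for any $\bO_L\subset\bW\cap\operatorname{Lie}\mathbf{L}$. This suffices because the minimum in \eqref{kappa} is attained at a Levi subgroup defined over $F$. (For a complex group, use the same minimizing Levi subgroup in both factors of the complexification.) For the upper bound in part (iii), Theorem \ref{lower} and Proposition \ref{dominate} allow us to take $\Psi=\widehat{\cO_L}$ for any $\cO_L\subset\WF(\pi)\cap\fl$.

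It remains to show that $\kappa_F(\overline{\cO})=\kappa(\overline{\bO})$ for every nonzero orbit $\cO\subset\bO(F)$ of $G_2$ and $\Sp(2n)$. Since $b$ is additive over simple factors, we need only consider Levi subgroups with simple derived group.

For $G_2$, the terms with $L=G$ agree, and the remaining terms are at least $2$. The value $2$ is attained over $F$ because $\overline{\cO}$ contains a long root vector. To see this, choose an element of $\cO$ with nonzero highest root component. Scaling by squares and by the square of a strictly dominant cocharacter contracts it to that component.

For $\Sp(2n)$, we compute both sides. Given a partition $\lambda$, let $\lambda|_m$ consist of its first $m$ boxes, read row by row. Let $o(\lambda)$ be the number of odd parts, and put $N(\lambda)=2\sum_ii\lambda_i+o(\lambda)$.

\begin{proposition}
Let $\cO$ be a nonzero nilpotent orbit of $\Sp(2n,F)$ with partition $\lambda$. Then $\kappa_F(\overline{\cO})$ and $\kappa(\overline{\bO})$ both equal the least of the numbers
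$$\frac{m(m+2)}{m(m+2)-N(\lambda|_m)},\qquad m=2,4,\ldots,2n,$$
together with $5/3$ if $\lambda_1=3$.
\end{proposition}

\begin{proof}
We minimize $\gamma=1-d(\bO_L)/b(\mathbf{L})$. For the orbit $\mu$ of $\Sp(m)$, the usual dimension formula gives $\gamma=N(\mu)/(m(m+2))$. If this orbit lies in $\overline{\bO}$, then $\mu\leq\lambda|_m$. Moving a box to a lower row does not decrease $N$, so $N(\mu)\geq N(\lambda|_m)$.

Divide the rows of $\lambda$ into blocks, each an even row or a pair $(a,a)$ of odd rows. Call $m$ a corner if $m=0$, or if $\lambda|_m$ stops at the end of a block or after $a-1$ boxes of an odd block. As a function of even $m$, $N(\lambda|_m)$ is affine between consecutive corners. Since $m(m+2)$ is strictly convex, the quotient $N(\lambda|_m)/(m(m+2))$ is smallest at a corner.

At a corner, $\overline{\cO}$ contains an element of $\mathfrak{sp}(m,F)$ of type $\lambda|_m$. Indeed, an element of $\cO$ is an orthogonal sum over the blocks, and each summand can be scaled to zero. An odd block is regular nilpotent in a split Levi subalgebra $\mathfrak{gl}(a)$. It degenerates to the regular nilpotent of $\mathfrak{gl}(a-1)$, which is an orthogonal sum of two even blocks of size $a-1$.

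Next, let $\mu$ be a nonzero orbit of $\GL(k)$ lying in $\overline{\bO}$, and put $\Sigma=\sum i\mu_i$. The orbit $\mu\cup\mu$ of $\Sp(2k)$ also lies in $\overline{\bO}$. The two values of $\gamma$ are
$$\frac{2\Sigma-2}{k^2+k-2}\qquad\text{and}\qquad\frac{2\Sigma-(k-o(\mu))/2}{k^2+k}.$$
The second is at most the first unless $k-o(\mu)=2$, that is, unless $\mu$ is $(2,1,\ldots,1)$ or $(3,1,\ldots,1)$. In the former case $b/d=(k+2)/2\geq2$, and $m=2$ already gives $2$. In the latter case $\lambda_1\geq3$, and $b/d=(k^2+k-2)/(4k-6)\geq5/3$. If $\lambda_1\geq4$, then $m=4$ gives the smaller value $3/2$. If $\lambda_1=3$, then the block $(3,3)$ attains $5/3$ over $F$.
\end{proof}

\section{Two Corollaries and a Question}

The wave front set also controls the character away from the identity. As before, $\bW$ is the Zariski closure of $\WF(\pi)$.

\begin{corollary}
Suppose that $\kappa>0$ is smaller than the minimum in \eqref{kappa}, taken now over all connected centralizers of semisimple elements of $\mathbf{G}$. Then $|\Theta_\pi|^\kappa$ is locally integrable on all of $G$.
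\end{corollary}

\begin{proof}
Every element has conjugates arbitrarily close to a semisimple element $g$. By Theorem \ref{HC}, Proposition \ref{Lp}, and the argument of Lemma \ref{wf}, it suffices to show that the wave front set of $\Theta_\pi$ at $g$, translated to the identity, lies in $\bW$. For $F=\mathbb{R}$, this holds because $\Theta_\pi$ is killed by the annihilator of $\pi$, whose associated variety is $\bW$ \cite{BV}, \cite{R}.

For $p$-adic $F$, let $\xi$ be large in a closed cone meeting $\bW$ only at zero, and let $\Lambda$ be a small lattice. It suffices to show that $\int_\Lambda\overline{\psi}\langle\xi,X\rangle\,\pi(\exp X)\,dX=0$. Let $\exp\Lambda'$ be a congruence subgroup of radius about $\|\xi\|^{-2/3}$. On each of its cosets, the phase is a constant times a character $\exp Z\mapsto\overline{\psi}\langle\xi',Z\rangle$, where $\|\xi'-\xi\|/\|\xi\|$ is small. Write $\Theta_\pi\circ\exp=\widehat{\nu}$ near zero. The projection defined by this character has trace $\nu(\xi'+\Lambda'^\perp)=0$, so it vanishes.
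\end{proof}

For $\GL(n)$ and $\Sp(2n)$, every simple factor of a centralizer is the derived group of a Levi subgroup. So for these groups, the exact exponents of Theorem \ref{exponent} are also the exact exponents of local integrability on the whole group.

Following \cite{GGH}, we may also turn integrability into a bound on multiplicities.

\begin{corollary}
Let $F$ be $p$-adic, let $K$ be a compact open subgroup, and let $1<\kappa<\min(2,\kappa(\bW))$. Then, for all irreducible representations $\eta$ of $K$,
$$\dim\operatorname{Hom}_K(\eta,\pi)\leq C(\dim\eta)^{2/\kappa-1}.$$
\end{corollary}

We may shrink $K$, so that $\Theta_\pi\in L^\kappa(K)$. The character of $\eta$ has $L^2$ norm one and is bounded by $\dim\eta$, and the corollary follows from H\"older's inequality.

Theorem \ref{upper} holds in every residue characteristic, but our lower bound relies on good elements and on DeBacker's theorems. We do not know whether this restriction is necessary.

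\begin{question}
Does Theorem \ref{lower} hold for split groups over every $p$-adic field?
\end{question}

\begin{thebibliography}{GGH}
\bibitem[AD]{AD} J. Adler and S. DeBacker, \emph{Some applications of Bruhat-Tits theory to harmonic analysis on the Lie algebra of a reductive $p$-adic group}, Michigan Math. J. 50 (2002).
\bibitem[AK]{AK} J. Adler and J. Korman, \emph{The local character expansion near a tame, semisimple element}, Amer. J. Math. 129 (2007).
\bibitem[BV]{BV} D. Barbasch and D. Vogan, \emph{The local structure of characters}, J. Funct. Anal. 37 (1980).
\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{A local trace formula for the Gan-Gross-Prasad conjecture for unitary groups: the Archimedean case}, Ast\'erisque 418 (2020).
\bibitem[BM]{BM} W. Borho and R. MacPherson, \emph{Repr\'esentations des groupes de Weyl et homologie d'intersection pour les vari\'et\'es nilpotentes}, C. R. Acad. Sci. Paris 292 (1981).
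\bibitem[CG]{CG} N. Chriss and V. Ginzburg, \emph{Representation Theory and Complex Geometry}, Birkh\"auser, 1997.
\bibitem[D1]{D1} S. DeBacker, \emph{Parametrizing nilpotent orbits via Bruhat-Tits theory}, Ann. of Math. 156 (2002).
\bibitem[D2]{D2} S. DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
\bibitem[DLP]{DLP} C. De Concini, G. Lusztig, and C. Procesi, \emph{Homology of the zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math. Soc. 1 (1988).
\bibitem[GGH]{GGH} I. Glazer, J. Gordon, and Y. Hendel, \emph{Integrability and singularities of Harish-Chandra characters}, arXiv:2312.01591.
\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible Invariant Distributions on Reductive $p$-adic Groups}, Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.
\bibitem[Ha]{Ha} B. Harris, \emph{Fourier transforms of nilpotent coadjoint orbits for $\GL(n,\mathbb{R})$}, arXiv:1209.4122.
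\bibitem[He]{He} D. Heifetz, \emph{$p$-adic oscillatory integrals and wave front sets}, Pacific J. Math. 116 (1985).
\bibitem[Ht]{Ht} R. Hotta, \emph{On Joseph's construction of Weyl group representations}, T\^ohoku Math. J. 36 (1984).
\bibitem[HK]{HK} R. Hotta and M. Kashiwara, \emph{The invariant holonomic system on a semisimple Lie algebra}, Invent. Math. 75 (1984).
\bibitem[Ho]{Ho} R. Howe, \emph{The Fourier transform and germs of characters (case of $\GL_n$ over a $p$-adic field)}, Math. Ann. 208 (1974).
\bibitem[J]{J} A. Joseph, \emph{On the variety of a highest weight module}, J. Algebra 88 (1984).
\bibitem[K]{K} S. Kato, \emph{A homological study of Green polynomials}, Ann. Sci. \'Ecole Norm. Sup. 48 (2015).
\bibitem[L]{L} G. Lusztig, \emph{Cuspidal local systems and graded Hecke algebras I}, Publ. Math. IH\'ES 67 (1988).
\bibitem[MS]{MS} E. Miller and B. Sturmfels, \emph{Combinatorial Commutative Algebra}, Springer, 2005.
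\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. 196 (1987).
\bibitem[R]{R} W. Rossmann, \emph{Picard-Lefschetz theory and characters of a semisimple Lie group}, Invent. Math. 121 (1995).
\bibitem[T]{T} C.-C. Tsai, \emph{On local integrability results for $p$-adic reductive groups}, arXiv:2604.15079.
\bibitem[V]{V} V. S. Varadarajan, \emph{Harmonic Analysis on Real Reductive Groups}, Lecture Notes in Math. 576, Springer, 1977.
\end{thebibliography}

\end{document}
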